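\documentclass[11pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\C}{\mathcal C}
\newcommand{\HH}{\mathcal H}
\newcommand{\mult}{\mathsf m}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\wt}{wt}

\begin{document}
\begin{center}
{\Large Every Ramsey set is density Ramsey}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{3mm}

{\small\emph{AI disclosure.} This paper was written by Claude, an AI model.
It has not been checked by a human referee or a proof assistant.
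Borrowed ideas are credited in the closing remarks.\par}

\begin{abstract}
We prove that a finite Euclidean set is Ramsey if and only if it is density
Ramsey. This gives the Szemer\'edi-type form of the classification of Ramsey
sets, including those that embed in no transitive set.
\end{abstract}

Write $W\to(A)_r$ if every $r$-colouring of $W$ contains a monochromatic
congruent copy of $A$. A finite Euclidean set $A$ is \emph{Ramsey}
\cite{EGMRSS} if for each $r$ we have $\R^n\to(A)_r$ for some $n$. It is
\emph{density Ramsey} if for each $\delta>0$ there is a finite nonempty
Euclidean set $V$ such that any $\delta|V|$ or more of its points contain a
congruent copy of $A$. Ramsey sets are spherical \cite{EGMRSS}, but
P\'alv\"olgyi's heptagon \cite{Pal} shows that the converse fails, and the
Ramsey sets have now been classified by an algebraic criterion \cite{OAI}.
That classification concerns colourings only. We show that it also solves the
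density problem, which Frankl and R\"odl \cite{FR} had solved for simplices.

\begin{theorem}\label{thm:main}
A finite Euclidean set is Ramsey if and only if it is density Ramsey.
\end{theorem}

For example, any five or fewer points on a circle are Ramsey \cite{OAI}, and
hence density Ramsey, although almost every cyclic quadrilateral embeds in no
finite transitive set \cite{LRW}. Averaging over translates of $tV$ gives
another consequence. For each Ramsey set $A$ and each $\delta>0$ there is an
$n$ such that every measurable subset of $\R^n$ with upper density at least
$\delta$ contains a copy of $tA$ for \emph{every} $t>0$.

The proof needs a closure property that is of interest by itself.

\begin{theorem}\label{thm:witness}
For every Ramsey set $Y$ and every $r$, there is a finite set $W$ such that
$W\to(Y)_r$ and $W$ is itself Ramsey.
\end{theorem}

Our model is Furstenberg's proof of Szemer\'edi's theorem \cite{Fur}. In that
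approach, recurrence can be carried through a compact extension by applying
van der Waerden's theorem inside a longer progression.
Theorem~\ref{thm:witness} supplies our substitute for the longer progression.
The second difficulty is that the size of $A$ is fixed, so we cannot average
over large copies. A Gaussian field whose correlation length is comparable to
$A$ is neither almost periodic nor mixing on that scale. We treat such fields
directly in Section~\ref{sec:gauss}, and relative to a factor in
Section~\ref{sec:lift}.

Throughout, $F$ is a countable real closed subfield of $\R$ containing the
coordinates of the given set, and all configurations have coordinates in $F$.
We write $F^{(\infty)}$ for the finitely supported sequences over $F$.
Copies are congruent unless another scale is specified.

\section{Ramsey sets have Ramsey witnesses}\label{sec:witness}

Let $\mult:F\otimes_\Q F\to F$ be multiplication. A \emph{form} on $F^n$ is an
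expression
\[
 q(x)=\sum_{\alpha,\beta=0}^nQ_{\alpha\beta}\,(x_\alpha\otimes x_\beta),
 \qquad x_0=1,\quad Q_{\alpha\beta}\in F\otimes_\Q F.
\]
It has \emph{weight} $t$ if $\mult(Q_{\alpha\beta})=t\delta_{\alpha\beta}$ for
$1\le\alpha,\beta\le n$. Weights add, and a substitution $x=b+Ly$ with
$L^{\mathsf T}L=t'I$ multiplies the weight by $t'$. The classification theorem
of \cite{OAI} reads as follows.

\begin{quote}
\emph{Let a finite set $Y$ affinely span $\R^d$, and let $F_0$ be the field
generated by its coordinates. Then $Y$ is Ramsey if and only if some form of
weight $1$ with coefficients in $F_0\otimes_\Q F_0$ vanishes on $Y$.}
\end{quote}

For sufficiency, $Y$ need not span, since a form restricts to the affine hull.
The coefficients may also lie in $F\otimes_\Q F$. To see this, take an
$F_0$-basis $(e_a)$ of $F$ and write $q=\sum(e_a\otimes e_b)q_{ab}$, with
$q_{ab}$ defined over $F_0$. Each $q_{ab}$ vanishes on $Y$. If $\pi:F\to F_0$
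is $F_0$-linear and $\pi(1)=1$, then $\sum(\pi(e_ae_b)\otimes1)q_{ab}$ has
weight $1$.

Fix a Ramsey set $Y=\{y_1,\ldots,y_k\}$ spanning $F^d$, with $k\ge2$. A tuple
$(x_1,\ldots,x_k)$ in $F^n$ is a \emph{copy of weight $t$} if
$|x_i-x_j|^2=t|y_i-y_j|^2$ for all $i,j$. Let $\Gamma$ be the free group with
a generator $\bar x$ for each nonzero $x\in F^n$, and put $\bar0=1$. A
\emph{monomial} is a formal product of two kinds of factors: tuples
$(\bar x_1,\ldots,\bar x_k)$ coming from copies of any weight, and diagonal
tuples $(g,\ldots,g)$ with $g\in\Gamma$. Its \emph{value} is the product in
$\Gamma^k$. Its weight $\wt$ is the total weight of the copies used.

\begin{lemma}\label{lem:monomials}
For every $\varepsilon>0$ there are $n$ and monomials $U,V$ with the same
value such that $\wt(V)<\varepsilon\wt(U)$.
\end{lemma}
\begin{proof}
It suffices to obtain the ratio $2\varepsilon$ for rational
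$\varepsilon\in(0,1)$. We first make the values agree in the abelianization,
then in a nilpotent quotient, and then exactly.

\emph{Step 1.} Put $r=\lceil2k/\varepsilon\rceil^k$. By compactness there is
a finite $S$ with $S\to(Y)_r$. Since $F$ is real closed, Tarski's transfer
principle lets us take $S\subset F^n$. For each copy $x$ of weight $1$ in $S$,
consider the vector $(\one_{x_1},\ldots,\one_{x_k})$ in $(\R^S)^k$ modulo the
diagonal. Let $\mathcal K$ be the convex hull of these vectors.

We claim that $\mathcal K$ meets
$\varepsilon\operatorname{conv}(\mathcal K\cup\{0\})$. Otherwise, separation
and rescaling give functions $\Phi_i:S\to\R$ with $\sum_i\Phi_i=0$ and
\[
 \varepsilon<\sum_i\Phi_i(x_i)\le1
\]
for every such copy. Split $[0,2)$ into $\lceil2k/\varepsilon\rceil$ equal
intervals, and colour $p\in S$ by the intervals containing
$\Phi_1(p),\ldots,\Phi_k(p)$ modulo $2$. On a monochromatic copy,
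$\sum_i\Phi_i(x_i)=\sum_i(\Phi_i(x_i)-\Phi_i(x_1))$ is within $\varepsilon$ of
an even integer. This contradiction proves the claim.

The two polytopes are rational, so they have a rational common point. Clear
denominators, and absorb the diagonal discrepancy by adding constant tuples,
which are copies of weight $0$. We obtain two lists of copies, of equal length
$\ell$, with total weights $M>0$ and at most $\varepsilon M$. For each $i$,
the $i$th points of one list are a rearrangement of the $i$th points of the
other.

\emph{Step 2.} Let $\gamma_c$ denote the lower central series. For every
$c\ge2$ there is a nonempty positive word $w(X_1,\ldots,X_\ell)$ that uses
all variables equally often and is invariant, modulo $\gamma_c$, under
permuting them. For $c=2$ take $X_1\cdots X_\ell$. Given $w$ for $c$, the
words $w(X_{\sigma(1)},\ldots,X_{\sigma(\ell)})$ are congruent modulo
$\gamma_c$, so they commute modulo $\gamma_{c+1}$. Their product over all
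$\sigma$ therefore works for $c+1$.

Substitute our two lists into the word for $c=k$. This gives monomials $U,V$
with $\wt(V)\le\varepsilon\wt(U)$ and $V_i^{-1}U_i\in\gamma_k(\Gamma)$ for
every $i$.

\emph{Step 3.} Call a requirement \emph{cheap} if it can be met by monomials
of arbitrarily small weight. Prescribing two coordinates $i\ne j$ of the value
is cheap. Indeed, let $p_0,\ldots,p_J$ be equally spaced from $x$ to $x'$.
There is a copy of weight $O(J^{-2})$ whose $i$th and $j$th points are
$p_{a-1}$ and $p_a$. Follow it by the diagonal factor $\bar p_a^{-1}$, and
multiply over $a$. The product has weight $O(1/J)$, and its two coordinates
are $\bar x(\bar x')^{-1}$ and $1$. The cases $x=0$ and $x'=0$, together with
diagonal factors, give all of $\Gamma\times\Gamma$.

Put $[g,h]=ghg^{-1}h^{-1}$, and let $c=[g_1,\ldots,g_k]$ be a left-normed
commutator. It is cheap to find $P,Q$ with $P_i=cQ_i$ and $P_j=Q_j$ for all
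$j\ne i$. Start with $P_i=g_1$ and $Q$ empty. Suppose that $P_i=c'Q_i$, and
that we want to add $j$ to the coordinates where $P$ and $Q$ agree. Cheaply
choose $R$ with $R_j=P_j^{-1}$ and $R_i=Q_i^{-1}g$, where $g$ is the next
entry of $c$. Then $PRQ$ and $QRP$ agree at $j$ and wherever $P,Q$ agreed.
Their $i$th coordinates are $c'gQ_i$ and $gc'Q_i$, so $c'$ is replaced by
$[c',g]$. After $k-1$ steps we are done. Interchanging $P,Q$ gives $c^{-1}$.

Now $V^{-1}U$ is a finite product of tuples, each having such a commutator or
its inverse in one coordinate and $1$ elsewhere. Write $V^{-1}U=\rho\zeta$,
where $\zeta$ is the last of them, and cheaply choose $P=\zeta Q$. Then
$(VP)^{-1}(UQ)=P^{-1}\rho P$ is a product of the same kind with one factor
fewer. Repeating this makes the values equal, at an arbitrarily small cost in
weight.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:witness}]
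By the Hales--Jewett theorem \cite{HJ}, choose $T$ such that every
$r$-colouring of $\{1,\ldots,k\}^T$ has a monochromatic line. Put $M=T!$.
After scaling all points, Lemma~\ref{lem:monomials} gives $U,V$ with the same
value, $\wt(U)-\wt(V)=1/M$ and $\wt(V)<1/M^2$. Put $\kappa=1/M-M\wt(V)>0$.
The monomials
\[
 V_t=U^{M/t-1}V^{M-M/t+1}\qquad(1\le t\le T)
\]
have a common value $(u_1,\ldots,u_k)$, and $\wt(V_t)=1/t-\kappa$.

Let $\tau:\Gamma\to(F\otimes_\Q F,+)$ be the homomorphism with
$\tau(\bar x)=\sum_jx_j\otimes x_j$. Expanding $V_1$ shows that
$\tau(u_i)=q_0(y_i)$ for a form $q_0$ on $F^d$ of weight $1-\kappa$. Let $q_Y$
be a form of weight $1$ vanishing on $Y$, and define
\[
 q(b)=(q_Y-q_0)(b/\sqrt\kappa)-(q_Y-q_0)(0),\qquad b_i=\sqrt\kappa\,y_i.
\]
Then $q$ has weight $1$, $q(0)=0$, and
\begin{equation}\label{eq:balance}
 \tau(u_i)+q(b_i)\quad\text{does not depend on }i.
\end{equation}

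Call elements of $\mathcal L=F^n\times F^d$ \emph{letters}, and put
$\Theta(x,b)=\tau(\bar x)+q(b)$. Extend $\Theta$ to finitely supported
sequences of letters by summation. On each $\mathcal L^\ell$ it is a form of
weight $1$. We claim that every $r$-colouring of these sequences has a
monochromatic copy of $Y$ on which $\Theta$ is constant.

Let $S$ be the free semigroup on $\mathcal L$. Its words are coloured by
padding them with zeros. Recall that the ultrafilters on $S$ form a semigroup
$\beta S\supset S$, where $C\in gh$ means
$\{a:\{a':aa'\in C\}\in h\}\in g$. It has an idempotent $p$ such that
$p\,\beta S\,p$ is a group \cite{HS}. Each ultrafilter contains exactly one
colour class, which we call its colour. Define a homomorphism
$\theta:\Gamma\to p\,\beta S\,p$ and elements $h_i$ by
\[
 \theta(\bar x)=\bigl(p\,(x,0)\,p\bigr)\bigl(p\,(0,0)\,p\bigr)^{-1},
 \qquad h_i=\theta(u_i)\,p\,(0,b_i)\,p.
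\]
Colour $(i_1,\ldots,i_T)$ by the colour of $h_{i_1}\cdots h_{i_T}$, and take a
monochromatic line. Let $t$ be its number of variable positions. In each of
them, expand $u_i$ using $V_t$. The $k$ ultrafilters of the line become
\[
 g_0\,\lambda_{1i}\,g_1\cdots\lambda_{Ji}\,g_J\qquad(1\le i\le k),
\]
where the $g_j\in\beta S$ do not depend on $i$, and each
$(\lambda_{ji})_{i\le k}$ is a tuple of letters forming a copy of some weight.
These weights sum to $t(\wt(V_t)+\kappa)=1$. By \eqref{eq:balance},
$\sum_j\Theta(\lambda_{ji})$ does not depend on $i$.

Using the definition of the product and intersecting $k$ members of an
ultrafilter at each stage, choose words $a_0,\ldots,a_J$ successively so that
all the words $a_0\lambda_{1i}a_1\cdots\lambda_{Ji}a_J$ have the colour of the
line. They form a copy of $Y$ with constant $\Theta$, proving the claim.

By compactness, the claim holds inside a finite $W_0\subset\mathcal L^\ell$.
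Add a coordinate $t_c$, with unit vector $e_c$, for each value
$c\in\Theta(W_0)$, and put
\[
 W=\{(w,e_{\Theta(w)}):w\in W_0\}.
\]
Copies with constant $\Theta$ lift to copies in $W$, so $W\to(Y)_r$. The form
\[
 \Theta(w)+\sum_c\bigl(t_c\otimes t_c-(1+c)(t_c\otimes1)\bigr)
\]
has weight $1$ and vanishes on $W$. Hence $W$ is Ramsey.
\end{proof}

\section{Invariant random sets}\label{sec:systems}

From now on, fix a Ramsey set $A$ with $s$ points. Let $G$ be the direct sum
of countably many copies of $F(\sqrt{-1})\subset\mathbb C$, called
\emph{planes}, with its Euclidean norm. Let $G_N$ consist of the vectors that
vanish in the first $N$ planes. Let $\Sigma_N$ be generated by the
transpositions of planes beyond the $N$th and the rotations of one such plane
by a unit element of $F(\sqrt{-1})$. The countable group $\Sigma_0$ is
amenable, being an increasing union of virtually abelian groups.

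A \emph{system} is a standard probability space $(X,\mu)$ with a
measure-preserving action of $G\rtimes\Sigma_0$. Translations are denoted by
$T_v$, and $T_vf=f\circ T_v$. Functions are real and null sets are ignored.
We identify factors with invariant $\sigma$-algebras. For a factor $Z$, the
conditional measures are $\mu_z$, and $X_Z^j$ is the system of $j$ points
sampled independently over $Z$.

A function or set is \emph{$N$-tame} if it is $\Sigma_N$-invariant, and
\emph{tame} if this holds for some $N$. A bounded function $f$ is
\emph{continuous} if, for some $N$, it is $N$-tame and
\[
 \|T_vf-f\|_2\to0\qquad\text{as }|v|\to0,\ v\in G_N.
\]
Since $\Sigma_N$ can move any $v\in G_N$ into any $G_{N'}$, the choice of $N$
is immaterial. The continuous functions form an invariant algebra, and so
generate a factor $\C(X)$. By approximation in $L^2$, every bounded tame
$\C(X)$-measurable function is continuous. Conditional expectation onto a
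factor preserves both tameness and continuity.

A \emph{continuous relation} on $X$ is a family of equivalence relations
$\sim_x$ on some $G_N$, measurable in $x$ and equivariant under
$G_N\rtimes\Sigma_N$, such that $\mu(0\not\sim v)\to0$ as $|v|\to0$.
Equivariance under translations means that $v\sim_{T_ux}v'$ exactly when
$v+u\sim_xv'+u$. Translating the event $\{v\sim v'\}$ by $u$ changes it by
measure at most $2\mu(0\not\sim u)$, so this event belongs to $\C(X)$. The
intersection of two continuous relations is continuous.

We next fix the way in which configurations are placed in $G$. For $t\le s$
and $n\ge1$, define $\iota^t_n:F^{(\infty)}\to G_N$ by putting the entry
$y_j/\sqrt{sn}$ in each of $n$ planes reserved for the pair $(t,j)$. Then
\[
 \iota=\iota^1_{n_1}+\cdots+\iota^s_{n_s}
\]
is a linear isometry. We always take $N$ so large that the objects under
discussion are $N$-tame. The choice of reserved planes then does not affect
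any integral below. Fix a nonprincipal ultrafilter on $\mathbb N$, and write
$\Lim=\lim_{n_1}\cdots\lim_{n_s}$ for the iterated limit along it.

A tame set $B\subset X$ is \emph{recurrent} if, for every Ramsey set $Y$ and
every continuous relation on $X$, there is a copy $Y'\subset F^{(\infty)}$ of
$Y$ with
\begin{equation}\label{eq:recurrent}
 \Lim\,\mu\{x:T_{\iota y}x\in B\text{ and }\iota y\sim_x\iota y'
                  \text{ for all }y,y'\in Y'\}>0.
\end{equation}
A system $Z$ is \emph{good} if, whenever $Z$ is a factor of a system $X$,
every tame set of positive measure in $Z\vee\C(X)$ is recurrent.

Finally, for a factor $Z$ of $X$, consider the functions
\begin{equation}\label{eq:kernel}
 (Kh)(x)=\int K(x,t)h(t)\,d\mu_z^{\otimes j}(t),
\end{equation}
where $j\ge1$, $K$ is continuous on $X_Z^{j+1}$, $h$ is bounded on $X_Z^j$,
and $z$ is the image of $x$. Their finite sums form an invariant algebra.
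Let $Z^+=Z^+(X)$ be the factor it generates. It contains $Z$ and $\C(X)$.

The next three propositions are proved in
Sections~\ref{sec:gauss}--\ref{sec:mixing}.

\begin{proposition}\label{prop:base}
The one-point system is good.
\end{proposition}

\begin{proposition}\label{prop:lift}
The join of a chain of good factors is good. If $Z$ is a good factor of $X$,
then so is $Z^+$.
\end{proposition}

\begin{proposition}\label{prop:mixing}
Suppose that $Z^+=Z$. For distinct $y_1,\ldots,y_s\in F^{(\infty)}$ and
bounded tame $f_1,\ldots,f_s$,
\[
 \Lim\int\prod_iT_{\iota y_i}f_i\,d\mu
 =\Lim\int\prod_iT_{\iota y_i}\E(f_i\mid Z)\,d\mu.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A density Ramsey set is Ramsey, by taking the largest colour class. Suppose
that our Ramsey set $A$ is not density Ramsey. Then, for some $\delta>0$,
every finite subset of $G$ has a subset of relative size at least $\delta$
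with no copy of $A$.

Let $X$ be the compact space of all subsets of $G$ with no copy of $A$. Put
$T_vx=x-v$ and $B=\{x:0\in x\}$. Apply the assumption to a F{\o}lner sequence
in $G$, translate at random, and take a weak limit. This gives a
$G$-invariant probability measure with $\mu(B)\ge\delta$. Such measures form a
compact convex set preserved by the amenable group $\Sigma_0$, so we may take
$\mu$ to be $\Sigma_0$-invariant too. Thus $X$ is a system and $B$ is tame.

By Propositions~\ref{prop:base} and~\ref{prop:lift} and Zorn's lemma, $X$ has
a maximal good factor $Z$, and $Z^+=Z$. The set
$D=\{\E(\one_B\mid Z)\ge\delta/2\}$ is tame and has positive measure, so it is
recurrent. Use the relation with a single class to obtain a copy
$\{y_1,\ldots,y_s\}$ of $A$ satisfying \eqref{eq:recurrent} for $D$. By
Proposition~\ref{prop:mixing},
\[
 \Lim\int\prod_iT_{\iota y_i}\one_B\,d\mu
 \ge(\delta/2)^s\Lim\int\prod_iT_{\iota y_i}\one_D\,d\mu>0.
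\]
But the integrand on the left is identically zero, since no $x\in X$ contains
a copy of $A$.
\end{proof}

\section{Continuous sets and Gaussian space}\label{sec:gauss}

Let $\gamma$ be the standard Gaussian measure on $\R^m$. For independent
$\xi,\xi'$ with law $\gamma$, put $\xi^t=t\xi+\sqrt{1-t^2}\,\xi'$ and
\[
 e_t(C)=\PP(\xi\in C,\ \xi^t\notin C).
\]
We use two standard facts. The first is hypercontractivity \cite{Jan}. It
implies that the $L^p$ norms, $2\le p<\infty$, of polynomials of bounded
degree are equivalent uniformly in $m$, and that
\begin{equation}\label{eq:hyper}
 \PP(\xi,\xi^t\in C)\le\gamma(C)^{2/(1+t)}\qquad(0<t<1).
\end{equation}
The second is the central limit theorem of Nualart--Peccati and Peccati--Tudor
\cite{NP,PT}. Consider a sequence of random vectors whose components are
multiple Wiener integrals of fixed orders. It converges in law to a centred
Gaussian vector if the covariances converge and, for each component with
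kernel $f$ of order $d$, the contractions $f\otimes_af$ tend to zero for
$0<a<d$.

\begin{lemma}\label{lem:gauss}
Let $\rho$ be a $k\times k$ matrix with unit diagonal such that $\rho-\beta J$
is positive semidefinite, where $\beta>0$ and $J$ is the all-ones matrix. Let
$\xi_1,\ldots,\xi_k\in\R^m$ be jointly Gaussian and centred, with
$\E\xi_i\xi_j^{\mathsf T}=\rho_{ij}I$. Suppose that Borel sets
$C_m\subset\R^m$ satisfy
\[
 \liminf_m\gamma(C_m)>0,\qquad\lim_{t\uparrow1}\limsup_me_t(C_m)=0.
\]
Then $\PP(\xi_1,\ldots,\xi_k\in C_m)$ does not tend to zero.
\end{lemma}
\begin{proof}
Take limits in $m$ along a nonprincipal ultrafilter. The $L^2$-bounded
sequences in the $d$th Wiener chaos, modulo null sequences, form a Hilbert
space $\HH_d$. Hypercontractivity makes multiplication of elements of bounded
degree well defined and continuous.

Call $P\in\HH_d$, $d\ge1$, \emph{prime} if it is orthogonal to every product
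$QR$ with $Q\in\HH_a$, $R\in\HH_{d-a}$ and $0<a<d$. The primes in $\HH_d$ are
the orthogonal complement of the top components of these products. Such a
component differs from $QR$ by terms of lower degree. By induction on $d$,
every element of $\HH_0\oplus\cdots\oplus\HH_d$ is therefore a limit of
polynomials in primes, of total degree at most $d$.

Let $f$ be the symmetric kernel of a prime $P$, viewed as a matrix with $a$
row indices and $d-a$ column indices. Its top singular vectors are symmetric
tensors, so primality says that its operator norm tends to zero. Hence
$\|f\otimes_af\|\le\|f\|_{\mathrm{op}}\|f\|\to0$. The same holds for each
$P(\xi_i)$, viewed in the Gaussian space generated by $\xi_1,\ldots,\xi_k$.
Also $\E P(\xi_i)P'(\xi_{i'})=\rho_{ii'}^d\langle P,P'\rangle$ for
$P,P'\in\HH_d$.

Let $P_1,P_2,\ldots$ be orthonormal primes of degrees $d_1,d_2,\ldots$.
The central limit theorem, applied to subsequences, shows that
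$(P_j(\xi_i))_{i,j}$ converges in law to a Gaussian array $(g_{ij})$. Its
columns are independent, and column $j$ has covariance
$(\rho_{ii'}^{d_j})_{i,i'}$.

If $f_d$ is the $d$th chaos component of $\one_C$, then
$e_t(C)=\sum_d(1-t^d)\|f_d\|_2^2$. Our hypothesis thus makes
$(\one_{C_m})$ an $L^2$ limit of sequences of bounded degree. We can therefore
choose countably many $P_j$ as above so that it is a limit of polynomials in
them. Truncate these polynomials to $[0,1]$. They converge in $L^2$ of the
limiting Gaussian measure to a function $\varphi$, with $0\le\varphi\le1$ and
positive mean, such that
\[
 \lim_m\PP(\xi_1,\ldots,\xi_k\in C_m)
   =\E\prod_{i=1}^k\varphi(g_{i1},g_{i2},\ldots).
\]

It remains to show that the right side is positive. By martingale convergence,
there are $\ell$ and a set $D\subset\R^\ell$ of positive measure on which the
conditional probability of $\{\varphi>0\}$, given the first $\ell$
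coordinates, exceeds $1-1/k$. As the columns are independent, it suffices to
show that all $k$ vectors $(g_{ij})_{j\le\ell}$ lie in $D$ with positive
probability. By the Schur product theorem we can write
\[
 g_{ij}=\beta^{d_j/2}\zeta_j+\eta_{ij},
\]
where $\zeta$ is standard Gaussian and $\eta$ is an independent centred
Gaussian array. For all sufficiently small $\eta$, the set
$\bigcap_i(D-(\eta_{ij})_{j\le\ell})$ has positive Lebesgue measure, by
continuity of translation in $L^1$. Such $\eta$ have positive probability,
and $(\zeta_j)_{j\le\ell}$ has a positive density.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:base}]
Let $B\in\C(X)$ be tame, with $\mu(B)=\delta>0$, and let $\sim$ be a
continuous relation. Pull back the set $\{v:T_vx\in B\}$ and the relation
$\sim_x$ by $\iota$, and apply $\Lim$ to their joint law. We obtain a random
set $\mathbf B\subset F^{(\infty)}$ and a random equivalence relation on
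$F^{(\infty)}$. Every point belongs to $\mathbf B$ with probability $\delta$.
Since $\one_B$ and $\sim$ are continuous,
\begin{equation}\label{eq:modulus}
 \PP\bigl(\one_{\mathbf B}(y)\ne\one_{\mathbf B}(y')\text{ or }y\not\sim y'\bigr)
 \le\omega(|y-y'|)
\end{equation}
for a bounded increasing function $\omega$ with $\omega(0+)=0$. We need a copy
of the given Ramsey set $Y=\{y_1,\ldots,y_k\}\subset F^d$ that lies in
$\mathbf B$ and in one class with positive probability.

The set $Y$ lies on a sphere, with centre $c$ say. The vectors
$\tilde y_i=(y_i-c,1)$ have a common norm $R$. Let $\Xi$ be an
$m\times(d+1)$ standard Gaussian matrix, independent of the random set and
relation, and put $\xi_i=\Xi\tilde y_i/R$. These vectors satisfy the
hypothesis of Lemma~\ref{lem:gauss} with $\beta=R^{-2}$. For $\xi\in\R^m$, let
$\hat\xi\in F^m$ be a Borel choice of a point within $1/m$ of $R\xi/\sqrt m$.
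Let $p_m$ be the probability that $\hat\xi_1,\ldots,\hat\xi_k$ all lie in
$\mathbf B$ and are equivalent. We claim that $p_m\not\to0$.

For a given sample, the equivalence classes partition
$\{\xi:\hat\xi\in\mathbf B\}$ into countably many Borel sets $C_\alpha$. Put
\[
 \sigma=\sum_\alpha\gamma(C_\alpha),\qquad
 \epsilon(t)=\sum_\alpha e_t(C_\alpha).
\]
Then $\E\sigma=\delta$, so $\PP(\sigma\ge\delta/2)\ge\delta/2$. Since
$|\xi-\xi^t|^2/m\to2(1-t)$ in probability, \eqref{eq:modulus} gives
$\limsup_m\E\epsilon(t)\le\omega(2R\sqrt{1-t})$. Choose $t_l\uparrow1$ making
this bound less than $\delta^24^{-l}/8$. By Markov's inequality, there are
$l(m)\to\infty$ such that, with probability at least $\delta/4$,
\begin{equation}\label{eq:sample}
 \sigma\ge\delta/2,\qquad
 \epsilon(t_l)\le\delta2^{-l-1}\quad(1\le l\le l(m)).
\end{equation}
For such a sample and large $m$, \eqref{eq:hyper} gives
\[
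 \delta/4\le\sigma-\epsilon(t_1)
 \le\max_\alpha\gamma(C_\alpha)^{(1-t_1)/(1+t_1)}.
\]
Thus the largest $C_\alpha$ has measure bounded below independently of $m$.
Choose a sample satisfying \eqref{eq:sample} for which the conditional
probability of the event defining $p_m$ is at most $4p_m/\delta$. If
$p_m\to0$, the largest sets $C_\alpha$ of these samples contradict
Lemma~\ref{lem:gauss}. This proves the claim.

Finally, $\Xi^{\mathsf T}\Xi/m\to I$ in probability. Approximation in $F$ and
Gram--Schmidt give an exact copy of $Y$ in $F^m$, depending only on $\Xi$,
whose distance from $(\hat\xi_i)$ tends to zero in probability. By
\eqref{eq:modulus}, passing to this copy changes $p_m$ by $o(1)$. Some fixed
copy therefore has the required property.
\end{proof}

\section{Lifting recurrence}\label{sec:lift}

The main step is the following lemma. A continuous kernel gives
finite-dimensional subspaces of $L^2(\mu_z)$, but these move when we
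translate. We stop this motion by conditioning on the values of the kernel at
infinitely many sample points.

\begin{lemma}\label{lem:lift}
If $Z$ is a good factor of $X$, then every tame $B\in Z^+$ of positive measure
is recurrent.
\end{lemma}
\begin{proof}
Fix a Ramsey set $Y$ with $k$ points and a continuous relation $\sim$ on $X$.
Put $\delta=\mu(B)$ and $\varepsilon^2=\delta/(36k)$.

\emph{A finite-rank approximation.} Approximate $\one_B$ in $L^2$ by a finite
sum $f=\sum_aK_ah_a$ of functions \eqref{eq:kernel}. The kernel
\[
 L(x,x')=\sum_a\int K_a(x,t)K_a(x',t)\,d\mu_z^{\otimes j_a}(t)
\]
is continuous on $X_Z^2$, being a sum of conditional expectations of
continuous functions. It defines a positive Hilbert--Schmidt operator $L_z$ on
$L^2(\mu_z)$, and $f$ is orthogonal to $\ker L_z$ on almost every fibre. Let
$\Pi_z$ be the spectral projection of $L_z$ for $[\eta,\infty)$. If the
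approximation is good enough and $\eta>0$ is small enough, the tame function
$\varphi$ given fibrewise by $\Pi_z\one_B$ satisfies
\begin{equation}\label{eq:approx}
 \|\one_B-\varphi\|_2^2<\delta\varepsilon^2/2.
\end{equation}
Avoiding countably many values, we also arrange that $\eta$ is almost surely
not an eigenvalue of $L_z$. The rank of $\Pi_z$ is at most
$M=\|L\|_\infty^2/\eta^2$.

Choose $N$ large enough for $B$, $L$ and $\sim$. For $v\in G_N$, let $\Pi_z^v$
be the corresponding projection for the kernel $L(T_vx,T_vx')$, and let
$V_z^v\subset L^2(\mu_z)$ be its range. On the fibre over $z$ we have
$T_v\varphi\in V_z^v$.

Let $\approx_z$ be the equivalence relation on $G_N$ generated by the pairs
with $\|\Pi_z^v-\Pi_z^{v'}\|<1$. It is equivariant. Since $L$ is continuous
and $\eta$ is almost surely outside the spectrum,
$\|\Pi_z^v-\Pi_z^0\|\to0$ in probability as $|v|\to0$. Thus $\approx$ is a
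continuous relation.

\emph{Conditioning on samples.} Let $\Omega$ be the system of infinite
sequences $(x_1,x_2,\ldots)$ sampled independently over $Z$, and put
$Z'=Z\vee\C(\Omega)$. Write $\nu$ for a conditional measure of $\Omega$ over
$Z'$. Note that $z$ is constant under $\nu$. We claim that, for almost every
$\nu$ and every class of $\approx_z$,
\begin{equation}\label{eq:claim}
 \dim\operatorname{span}\{\varphi(T_vx_1):v\text{ in the class}\}\le M^2,
\end{equation}
where functions are taken modulo $\nu$-null sets.

Choose orthonormal bases $\psi_1^v,\ldots,\psi_e^v$ of $V_z^v$ measurably in
$z$, and put $\Psi^v=(\psi_1^v,\ldots,\psi_e^v)$. The kernel of $\Pi_z^v$ is
$\Psi^v(x)\cdot\Psi^v(x')$. The kernels of positive powers of $L$ are
continuous, and $\Pi$ is a limit, in $L^2(X_Z^2)$, of polynomials in $L$ with
no constant term. Hence $\Psi^v(x_l)\cdot\Psi^v(x_{l'})$ is
$\C(\Omega)$-measurable for $l\ne l'$. The strong law of large numbers gives
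\[
 |\Psi^v(x_l)|^2=\lim_{J\to\infty}\frac1J
   \sum_{l'\le J,\ l'\ne l}\bigl(\Psi^v(x_l)\cdot\Psi^v(x_{l'})\bigr)^2,
\]
and also shows that the vectors $\Psi^v(x_l)$ span $\R^e$.

The whole Gram matrix of these vectors is therefore constant under $\nu$. It
determines indices $l_1,\ldots,l_e$ giving a basis, and the coefficients of
every $\Psi^v(x_l)$ in that basis. Consequently the space
\[
 \mathcal E^v=\operatorname{span}\{\psi_j^v(x_l):j\le e,\ l\ge1\}
\]
is spanned by the $e^2\le M^2$ functions $\psi_j^v(x_{l_i})$. It contains
$\varphi(T_vx_1)$.

Suppose that $\|\Pi_z^v-\Pi_z^{v'}\|<1$. Then $\Pi_z^{v'}$ maps $V_z^v$ onto
$V_z^{v'}$. By the strong law again,
\[
 (\Pi_z^{v'}\psi_j^v)(x_l)=\lim_{J\to\infty}\frac1J\sum_{l'\le J}
   \bigl(\Psi^{v'}(x_l)\cdot\Psi^{v'}(x_{l'})\bigr)\,\psi_j^v(x_{l'}).
\]
The coefficients in parentheses are constant under $\nu$, and a
finite-dimensional space is closed under almost sure limits. Hence
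$\mathcal E^{v'}\subset\mathcal E^v$, and equality holds by symmetry. This
proves \eqref{eq:claim}.

\emph{Colouring the witness.} Let $D\in Z'$ be the event that
\[
 \nu(x_1\in B)\ge\delta/2
 \quad\text{and}\quad
 \|\one_B(x_1)-\varphi(x_1)\|_{L^2(\nu)}\le\varepsilon.
\]
It is tame. The first condition has probability at least $\delta/2$, and by
\eqref{eq:approx} the second fails with probability less than $\delta/2$.
So $D$ has positive measure.

Choose $r$ so that a ball of radius $2$ in any Hilbert space of dimension at
most $M^2$ can be covered by $r$ sets of diameter $\varepsilon$. By
Theorem~\ref{thm:witness}, there is a Ramsey set $W$ with $W\to(Y)_r$. Regard
$\sim$ as a relation on $\Omega$ through $x_1$. Since $Z$ is good, $D$ is
recurrent in $\Omega$. Apply this to $W$ and to the intersection of $\sim$ and
$\approx$. Replacing $W$ by a copy, we get $\Lim\PP(H_\iota)>0$, where
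$H_\iota\in Z'$ is the event that $T_{\iota y}(x_1,x_2,\ldots)\in D$ for all
$y\in W$ and that all points of $\iota W$ are equivalent under both relations.

Fix $\iota$ and a conditional measure $\nu$ over $H_\iota$. For $y\in W$ put
$b_y=\one_B(T_{\iota y}x_1)$. Then $\int b_y\,d\nu\ge\delta/2$, and $b_y$ is
within $\varepsilon$ of $\varphi(T_{\iota y}x_1)$ in $L^2(\nu)$. By
\eqref{eq:claim}, the latter functions lie in a ball of radius $2$ in a space
of dimension at most $M^2$. Colour $y$ by a covering set containing its
function. On a monochromatic copy $Y'\subset W$ of $Y$, the $b_y$ are within
$3\varepsilon$ of each other. They are indicator functions, so
\[
 \int\prod_{y\in Y'}b_y\,d\nu\ge\delta/2-9k\varepsilon^2=\delta/4.
\]
Integrate over $H_\iota$. The measures in \eqref{eq:recurrent}, summed over
the finitely many copies $Y'\subset W$, are at least $\delta\,\PP(H_\iota)/4$.
One of these copies therefore has a positive limit.
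\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lift}]
Let $Z$ be the join of a chain of good factors $Z_\alpha$, and let
$\widetilde X$ be any extension of $Z$. Take a tame
$B\in Z\vee\C(\widetilde X)$ of positive measure, a continuous relation, and a
Ramsey set with $k$ points. For some $\alpha$, the tame set
\[
 D=\{\E(\one_B\mid Z_\alpha\vee\C(\widetilde X))>1-1/(2k)\}
\]
has positive measure, and so is recurrent. The event in \eqref{eq:recurrent}
for $D$ belongs to $Z_\alpha\vee\C(\widetilde X)$. Conditionally on it, the
corresponding event for $B$ has probability at least $1/2$, by the union
bound. Hence $B$ is recurrent.

Now let $Z$ be a good factor of $X$, and let $\widetilde X$ be any extension
of $Z^+(X)$. Let $\widehat X$ be the relatively independent joining of $X$ and
$\widetilde X$ over $Z^+(X)$. Continuous functions and kernels pull back to
continuous ones, so $Z^+(\widehat X)$ contains $Z^+(X)\vee\C(\widetilde X)$.
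Continuous relations on $\widetilde X$ also pull back. Lemma~\ref{lem:lift},
applied to $\widehat X$, shows that $Z^+(X)$ is good.
\end{proof}

\section{Why the remainder does not contribute}\label{sec:mixing}

In any system, let $L_N^2$ be the space of $N$-tame functions in $L^2$. For
$a\in F(\sqrt{-1})$, let $ae_j$ be the vector with entry $a$ in plane $j$. For
$j>N$, define $P_a$ on $L_N^2$ by applying $T_{ae_j}$ and then projecting
orthogonally onto $L_N^2$. By symmetry, $P_a$ depends only on $|a|$, so it is
a self-adjoint contraction.

For $h\in L_N^2$, each element of $\Sigma_N$ fixes $T_{ae_j}h$ once $j$ is
large. Every weak cluster point of this sequence is therefore $N$-tame, so
$T_{ae_j}h\to P_ah$ weakly. In particular, $P_a$ does not increase
$\|h\|_\infty$. Moving the planes to infinity one at a time shows that the
$P_a$ commute and that
\begin{equation}\label{eq:product}
 \langle T_vh,h'\rangle=\langle P_{a_1}\cdots P_{a_l}h,h'\rangle
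 \qquad(h,h'\in L_N^2)
\end{equation}
whenever $v\in G_N$ has nonzero entries $a_1,\ldots,a_l$.

\begin{lemma}\label{lem:smooth}
Let $H$ be $N$-tame with $|H|\le1$, and let $a\in F$ be positive. Every weak
cluster point of the sequence $h_n=P_{a/\sqrt n}^{2n}H$ is continuous.
\end{lemma}
\begin{proof}
For $h\in L_N^2$ and $j>N$, put $\Delta_h(b)=\|T_{be_j}h-h\|_2$. This is
subadditive in $b$, and $\Delta_h(b)^2=2\langle(1-P_b)h,h\rangle$. Summing the
translates of $h$ by the vertices of an equilateral triangle of side $|b|$
gives $3\|h\|_2^2+6\langle P_bh,h\rangle\ge0$, so $P_b\ge-1/2$. As
$(1-t)t^{4n}\le1/(4n)$ on $[-1/2,1]$, the spectral theorem gives
$\Delta_{h_n}(a/\sqrt n)\le1/\sqrt n$.

Every $b\in F(\sqrt{-1})$ is a sum of at most $|b|\sqrt n/a+2$ elements of
modulus $a/\sqrt n$. Hence $\Delta_{h_n}(b)\le|b|/a+2/\sqrt n$. A weak cluster
point $h$ is thus bounded and $N$-tame, with $\Delta_h(b)\le|b|/a$. Finally,
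$1-\prod t_i\le\sum(1-t_i)$ for $t_i\in[-1,1]$. By \eqref{eq:product}, every
$v\in G_N$ with entries $a_i$ satisfies
\[
 \|T_vh-h\|_2^2\le\sum_i\Delta_h(a_i)^2\le|v|^2/a^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mixing}]
We prove the assertion for $k\le s$ points by induction on $k$, with $\iota$
replaced by the sum of its last $k$ summands and $\Lim$ by the last $k$
limits. The case $k=1$ is immediate. Let $k\ge2$ and assume $|f_i|\le1$. By
telescoping, it suffices to show that the limit is zero when
$\E(f_l\mid Z)=0$ for some $l$. After relabelling and translating, we may
assume that $l=2$ and $y_1=0$.

Write the embedding as $u+w$, where $u$ is its first summand, with parameter
$n$, and $w$ is the sum of the others. Let $u_1,\ldots,u_M$ be versions of $u$
using disjoint sets of planes, also disjoint from those of $w$. By tameness,
the integral in question equals
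\[
 I=\int f_1\cdot\frac1M\sum_{a=1}^M\prod_{i\ge2}T_{u_ay_i+wy_i}f_i\,d\mu.
\]
Apply Cauchy--Schwarz and let $M\to\infty$. All off-diagonal terms are equal,
so
\[
 I^2\le\int\prod_{i\ge2}T_{wy_i}g_i\,d\mu,
 \qquad g_i=T_{u_1y_i}f_i\cdot T_{u_2y_i}f_i.
\]
For fixed $n$, the $g_i$ are fixed tame functions, and the planes of $w$ may
be moved as far out as needed. By induction, the inner $k-1$ limits of the
right side are unchanged when each $g_i$ is replaced by $\E(g_i\mid Z)$. They
are therefore at most $\|\E(g_2\mid Z)\|_2$.

Put $H=f_2\otimes f_2$ on $X_Z^2$. Since $y_2\ne0$, it has a nonzero
coordinate $c$; put $a=|c|/\sqrt s$. Even powers of the $P_b$ are commuting
positive contractions, so \eqref{eq:product} on $X_Z^2$ gives
\[
 \|\E(g_2\mid Z)\|_2^2=\langle T_{u_1y_2-u_2y_2}H,H\rangle
 \le\langle P_{a/\sqrt n}^{2n}H,H\rangle.
\]
By Lemma~\ref{lem:smooth}, the limit in $n$ of the last expression is
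$\langle K,H\rangle$ for a continuous function $K$ on $X_Z^2$. But $Kf_2$ is
measurable with respect to $Z^+=Z$, and hence
\[
 \langle K,H\rangle=\int f_2\cdot Kf_2\,d\mu=0.
\]
This completes the induction, and with it the proof of
Theorem~\ref{thm:main}.
\end{proof}

\paragraph{Closing remarks.}
A colouring theorem does not imply its density version in general.
K\v r\'i\v z \cite{Kriz} separated the two for differences of integers, and
Reiher, R\"odl and Sales \cite{RRS} did so for progressions and combinatorial
lines inside specially constructed sets. The closest earlier Euclidean density
result that I know is the theorem of Frankl and R\"odl \cite{FR} for simplices
and their products. P\'alv\"olgyi discusses the distinction in the concluding
section of \cite{Pal2}.

Section~\ref{sec:witness} uses the criterion of \cite{OAI} in both directions.
It also follows the scheme of the sufficiency proof there: products in a free
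group with equal values and very different weights, a minimal idempotent, and
the Hales--Jewett theorem. What is added is the control of $\Theta$, which
makes the witness Ramsey. The pair $PRQ$, $QRP$ comes from Mal'cev's semigroup
laws for nilpotent groups.

The overall induction is that of Furstenberg \cite{Fur}, and the use of a
colouring theorem to pass through a compact extension follows Bergelson and
Leibman \cite{BL}. Averaging over an amenable group of motions and isolating a
continuous factor were used for the chromatic number of the plane in
\cite{OAI2}, whose rigidity theorem is not needed here. The primes in
Lemma~\ref{lem:gauss} are a qualitative version of the decomposition of
Gaussian polynomials by De and Servedio \cite{DS}.

The proof gives no bound on the size or dimension of $V$. In particular, it
does not decide whether the number of colours needed to avoid a Ramsey set in
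$\R^n$ must grow exponentially with $n$, as it does for simplices \cite{FR}.

\end{document}
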